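\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\Crefname{claim}{Claim}{Claims}
\crefname{claim}{Claim}{Claims}

\newcommand{\eps}{\varepsilon}
\newcommand{\CONGEST}{$\mathsf{CONGEST}$\xspace}
\newcommand{\LOCAL}{$\mathsf{LOCAL}$\xspace}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Even}{\mathsf{Even}}
\newcommand{\Odd}{\mathsf{Odd}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
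\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\E}{\mathbb{E}}

\begin{document}
\title{A Superlogarithmic Lower Bound for \\ Distributed Dominating Set with Small Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every randomized algorithm that approximates minimum dominating set within a polylogarithmic factor needs $\Omega(\log^{3/2} n/(\log\log n)^2)$ rounds in the \CONGEST model. The bound holds for unweighted graphs, for the fractional problem, and for messages of up to $n^{1-\eps}$ bits, where $\eps>0$ is any constant.

With unbounded messages, an $O(\log\Delta)$ approximation on graphs of maximum degree $\Delta$ takes $O(\log n)$ rounds [Kuhn, Moscibroda, and Wattenhofer SODA'06]. The best algorithms with small messages take $O(\log^2\Delta)$ rounds [Kuhn, Moscibroda, and Wattenhofer SODA'06; Dory, Ghaffari, and Ilchi PODC'22]. Our result shows that the first running time is impossible with small messages, and so it separates the \LOCAL and \CONGEST models for this problem. To our knowledge, it is the first superlogarithmic lower bound in terms of $n$ for any approximation ratio $\Omega(\log n)$.

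We also show that the exponent of the message size is optimal: with messages of $O(n^{1+\eps})$ bits, an $O(\log \Delta)$ approximation can be computed in $O(\log n)$ rounds.
\end{abstract}

\section{Introduction}

A dominating set of a graph is a set of nodes whose closed neighborhoods cover the graph, and the minimum dominating set (MDS) problem asks for a smallest one. On an $n$-node graph of maximum degree $\Delta$, the sequential greedy algorithm achieves an $O(\log\Delta)$ approximation \cite{Joh74,Lov75}. A basic question in distributed graph algorithms is how many rounds it takes to match this guarantee. In the \CONGEST model, where a message has $O(\log n)$ bits, Jia, Rajaraman, and Suel gave a randomized algorithm with $O(\log n\log\Delta)$ rounds \cite{JRS02}. Kuhn, Moscibroda, and Wattenhofer improved this to $O(\log^2\Delta)$ rounds \cite{KMW06}. They also showed that $O(\log n)$ rounds suffice in the \LOCAL model, where messages may be arbitrarily long. Deterministic \CONGEST algorithms with polylogarithmic round complexity are known as well \cite{DKM19,FGG23}.

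Sparse graphs allow faster algorithms with small messages. For graphs of arboricity $\alpha$, Dory, Ghaffari, and Ilchi obtained an $O(\alpha)$ approximation in $O(\log\Delta)$ rounds of \CONGEST, and proved that this running time is nearly optimal \cite{DGI22}; see also \cite{AF26}. For general graphs, the same paper gives an $O(k\Delta^{2/k})$ approximation in $O(k^2)$ rounds, which sharpens the trade-offs of \cite{KW05,KMW06}. The quadratic running time for general graphs has not been improved in twenty years; see \cite{JPP26} for a recent account.

\subsection{MDS with Small Messages}

In terms of $n$, the known running times are $O(\log n)$ in \LOCAL and $O(\log^2 n)$ in \CONGEST. The faster algorithm collects the entire topology of clusters of diameter $O(\log n)$. It has remained open whether large messages are needed for this running time. Neither of the two standard lower bound methods can settle this question.

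The first method is indistinguishability. It gives the classic bound of $\Omega(\sqrt{\log n/\log\log n})$ rounds for polylogarithmic approximation \cite{KMW16}. Further locality lower bounds for MDS appear in \cite{FHY26}, and Khoury and Schild recently proved a bound of $\Omega(\log n/\log\log n)$ for maximal independent set \cite{KS26}. Arguments of this kind apply to the \LOCAL model. For our problem, they therefore cannot give more than $\Omega(\log n)$.

The second method is a reduction from two-party communication complexity across a small cut. It gives a nearly quadratic lower bound for exact MDS \cite{BCD19}. However, as observed in \cite{BCD19}, two parties obtain a $2$-approximation almost for free: each one dominates its own side of the cut optimally. So this method says nothing about a logarithmic ratio.

\subsection{Our Contribution}

Our main result is that small messages rule out an $O(\log n)$-round algorithm.

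\begin{restatable}{theorem}{ThmMain}\label{thm:main}
Let $\eps>0$ be a constant. Every randomized algorithm that uses messages of at most $n^{1-\eps}$ bits, and finds a polylogarithmic approximation of the minimum dominating set of an unweighted $n$-node graph with constant probability, needs
\[
\Omega\left(\frac{\log^{3/2} n}{(\log\log n)^2}\right)
\]
rounds. In particular, this bound holds in the \CONGEST model.
\end{restatable}

The theorem allows unlimited local computation and shared randomness. By Markov's inequality, it also covers algorithms whose ratio or running time is bounded only in expectation. The hard graphs have diameter $O(\sqrt{\log n})$, so in the \LOCAL model they can be solved exactly within that many rounds. The bound does not match the $O(\log^2 n)$ upper bound, and a factor of about $\sqrt{\log n}$ remains open (see \cref{rem:gap}).

\paragraph{General Trade-off} \cref{thm:main} is a special case of the following statement, which covers larger ratios and fractional solutions.

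\begin{restatable}{theorem}{ThmTradeoff}\label{thm:tradeoff}
For every $0<\eps<1$ there is a $c>0$ with the following property. Let $n,\rho\ge 2$, and suppose that $K=\frac{\log n}{\log(\rho\log n)}$ is at least $1/c$. Consider a randomized algorithm that uses messages of at most $n^{1-\eps}$ bits and runs for at most $cK^{3/2}/\sqrt{\log K}$ rounds. Then there is a connected unweighted $n$-node graph on which it outputs a fractional dominating set of size at most $\rho\cdot\opt$ with probability at most $n^{-c}$.
\end{restatable}

For example, $O(\log n)$ rounds do not suffice even for the ratio $2^{\log^{0.3}n}$. For $k\le\log n/\log\log n$ larger than a suitable constant, the ratio $n^{1/k}$ needs $\Omega(k^{3/2}/\sqrt{\log k})$ rounds. In contrast, the \LOCAL model achieves the ratio $n^{O(1/k)}$ in $O(k)$ rounds in this range \cite{KMW06,KMW16}. Hence, the $O(k^2)$ running time of the trade-off in \cite{DGI22} cannot be made linear in $k$.

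\paragraph{Upper Bound} Once a message is polynomially longer than $n$ bits, the \LOCAL running time becomes achievable.

\begin{restatable}{theorem}{ThmUB}\label{thm:upper}
For every constant $\eps>0$, there is a randomized algorithm with messages of $O(n^{1+\eps})$ bits that computes a dominating set of expected size $O(\log\Delta)\cdot\opt$ in an unweighted graph in $O(\log n)$ rounds.
\end{restatable}

Thus, the message size at which a logarithmic approximation becomes possible in $O(\log n)$ rounds is $n^{1\pm o(1)}$ bits.

\subsection{Our Techniques}

Our hard instance consists of $k\approx\log n/\log\log n$ phases. Limited bandwidth forces an algorithm to complete the phases in order, and distance forces each phase to take $R\approx\sqrt{\log n}/\log\log n$ rounds. The lower bound is the product $kR$.

The nodes are divided among many players, which are the points of a high-dimensional torus. In \cref{sec:gadget}, we construct two distributions of covering instances on this torus. They look the same in every ball of radius $R$, but their optima are far apart. The construction is a power of the familiar fact that the parity of a long path cannot be seen locally. Using several independent copies, we hide a \emph{key} that no player can learn within $R$ rounds.

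In \cref{sec:lb}, we chain the phases. For every phase, each player holds a table with one entry per key, and the table is much too large to send. The key of one phase points to the entries that together hide the key of the next phase. We encode this chain in a graph, so that every good dominating set reveals the last key. All phases use the same torus, and each phase multiplies the size of the graph by only a polylogarithmic factor. This leaves room for almost $\log n$ phases.

It remains to show that the chain cannot be followed faster. There is no two-party cut to argue about. Moreover, the messages of all players taken together may determine a key long before any single player knows it. We deal with this by making the irrelevant table entries independent across players. The effect of the relevant entries on the transcript then factors over the players, and each factor depends only on what one player has seen. The algorithm for large messages is in \cref{sec:upper}.

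\paragraph{Comparison to \cite{CW16,NDP11}} Pointer chasing is a standard source of round lower bounds \cite{NW93}. Chakrabarti and Wirth reduced it to streaming set cover using algebraic curves \cite{CW16}, and our encoding of the chain follows this idea. Related lower bounds are known for maximum coverage \cite{AK18}, and Assadi and Sundaresan recently settled the pass complexity of streaming set cover \cite{AS26}. Those models have no notion of distance, and $O(\log n)$ passes suffice for a logarithmic ratio in streaming. Nanongkai, Das Sarma, and Pandurangan made each pointer cost a traversal of the network, in a two-party reduction for random walks \cite{NDP11}. Hiding a relevant input among fake ones with the same marginal distribution goes back at least to \cite{ANRW15}, and the multiplicativity of fractional covers under products to \cite{Lov75}. The new parts here are a way to make each pointer cost $R$ rounds even for a large approximation ratio, and the analysis of the resulting many-player game.

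\section{Preliminaries}

We write $N^+_w$ for the set consisting of a node $w$ and its neighbors, and $\opt$ for the size of a minimum dominating set. Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. A \emph{fractional dominating set} assigns values $y_w\ge0$ such that the values in each $N^+_w$ sum to at least $1$. Its size is $\sum_w y_w$. An ordinary dominating set is the special case with values in $\{0,1\}$.

We use weak duality in the following form. Given packing values $x_w\ge 0$, let $X_w=\sum_{w'\in N^+_w}x_{w'}$ be the \emph{load} of $w$.

\begin{lemma}\label{lem:duality}
Every fractional dominating set satisfies $\sum_w x_w\le\sum_w y_wX_w$.
\end{lemma}

\begin{proof}
We have $\sum_w y_wX_w=\sum_{w'}x_{w'}\sum_{w\in N^+_{w'}}y_w\ge\sum_{w'}x_{w'}$.
\end{proof}

We also need the standard fact that conditioning a long random table on a likely event barely changes a typical entry. Here $\TV$ is the total variation distance.

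\begin{lemma}\label{lem:pinsker}
Let $g$ be a table of $M$ independent entries, each with distribution $\nu$ on a finite set. Let $\cR$ be a set of tables with $\Pr[g\in\cR]>0$, and let $\nu_\kappa$ be the distribution of the entry $g(\kappa)$ conditioned on $g\in\cR$. Then
\[
\frac1M\sum_{\kappa}\TV(\nu_\kappa,\nu)\le\sqrt{\frac{1}{2M}\ln\frac1{\Pr[g\in\cR]}}.
\]
\end{lemma}

\begin{proof}
The relative entropy of the conditioned table with respect to the unconditioned one is $\ln(1/\Pr[g\in\cR])$. The latter is a product distribution, so this is at least the sum of the relative entropies of the $\nu_\kappa$ with respect to $\nu$. Now apply Pinsker's inequality to each entry and use the concavity of the square root.
\end{proof}

\paragraph{Model} The nodes of the input graph communicate in synchronous rounds, in which each node may send a different message to each neighbor. Messages have $O(\log n)$ bits in \CONGEST and any length in \LOCAL. Each node $w$ must output its own value $y_w$. Initially, a node knows $n$, $\Delta$, its identifier, and the identifiers of its neighbors. The lower bounds allow arbitrary local computation and shared randomness.

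\section{Hiding One Bit}\label{sec:gadget}

We begin with the building block of a single phase. Let $R,m\geq 1$ be integers and let $q=4R+8$. The \emph{players} are the points of the torus $P=\Z_q^m$. Two distinct players are \emph{adjacent} if they differ by at most $1$ (modulo $q$) in every coordinate. Let $B_v$ be the set of players within distance $R$ of $v$. The \emph{cube} with corner $u$ is $K_u=u+\{0,1\}^m$. Any two players in a cube are adjacent.

Given a set $\Lambda$ of labels, a \emph{labeling} is a map $\ell:P\to\Lambda$, and a \emph{labeled cube} is a pair $(u,\lambda)$ with $\lambda:K_u\to\Lambda$. We say that $(u,\lambda)$ \emph{agrees} with $\ell$ at $v$ if $v\in K_u$ and $\lambda(v)=\ell(v)$. One should think of a labeled cube as a set that covers the players at which it agrees with $\ell$.

\begin{lemma}\label{lem:gadget}
Let $\delta=e^{-m/(2q^2)}$. There are a set $\Lambda$ of $4^m$ labels, a family $\cC$ of $4^m|P|$ labeled cubes, and two distributions $\Even$ and $\Odd$ on labelings, with the following properties:
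\begin{enumerate}[label=(\alph*)]
\item\label{it:hide} For each player $v$, the restriction of $\ell$ to $B_v$ has the same distribution under $\Even$ and $\Odd$.
\item\label{it:even} For each $\ell$ in the support of $\Even$, the set $P$ can be partitioned into $|P|/2^m$ members of $\cC$, each of which agrees with $\ell$ at all its points.
\item\label{it:odd} For each $\ell$ in the support of $\Odd$, there is a set $Y(\ell)$ of at least $(1-\delta)|P|$ players such that each member of $\cC$ agrees with $\ell$ at no more than $\delta2^m$ players of $Y(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View each coordinate as a cycle on $\Z_q$. Let $\beta=0$ for $\Even$ and $\beta=1$ for $\Odd$. Independently for each $j\in[m]$, choose $z_j\in\Z_q$ uniformly, and cut the two edges
\[
\{z_j,\ z_j+1\}\qquad\text{and}\qquad\{z_j+q/2+\beta,\ z_j+q/2+\beta+1\}
\]
of the $j$-th cycle. This leaves two paths, with $q/2+\beta$ and $q/2-\beta$ points. Since $q/2$ is even, both numbers are even under $\Even$ and both are odd under $\Odd$. The label $\ell(v)\in\{0,1\}^{2m}$ records, for each $j$, which of the edges $\{v_j-1,v_j\}$ and $\{v_j,v_j+1\}$ are cut.

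To obtain a member of $\cC$, choose a corner $u$. For each $j$, declare the edge $\{u_j,u_j+1\}$ to be uncut, and declare each of the edges $\{u_j-1,u_j\}$ and $\{u_j+1,u_j+2\}$ to be cut or uncut in any way. Each of these $4^m$ choices determines a label $\lambda(v)$ for every $v\in K_u$.

For property \ref{it:hide}, the labels in $B_v$ depend on a window of $2R+2=q/2-2$ consecutive edges in each cycle. The two cut edges are at least $q/2-1$ positions apart in both directions, so the window contains at most one of them. Each edge of the window is cut with probability $2/q$. These two facts determine the distribution of the cuts in the window, and neither depends on $\beta$. The cycles are independent, so the property follows.

For property \ref{it:even}, each cycle has a perfect matching of uncut edges. The products of these edges partition $P$ into cubes. For each such cube, declaring the true status of the outer edges gives a member of $\cC$ that agrees with $\ell$ at all its points.

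For property \ref{it:odd}, give the points of each path alternating signs, with $+1$ at both ends. Let $\sigma_j(z)$ be the sign of the point $z$ in the $j$-th cycle, and set
\[
\sigma(v)=\sum_{j=1}^m\sigma_j(v_j),\qquad Y(\ell)=\{v:\sigma(v)\ge m/q\}.
\]
The signs in each cycle sum to $2$. So for a uniform $v\in P$, the value $\sigma(v)$ is a sum of $m$ independent signs with total expectation $2m/q$. By Hoeffding's inequality, $v\notin Y(\ell)$ with probability at most $e^{-(m/q)^2/(2m)}=\delta$.

Now let $(u,\lambda)\in\cC$ agree with $\ell$ at some player, as otherwise there is nothing to prove. The label of this player shows that all $m$ edges $\{u_j,u_j+1\}$ are uncut. The ends of an uncut edge have opposite signs. Hence, for a uniform $v\in K_u$, the value $\sigma(v)$ is a sum of $m$ independent signs with expectation $0$. Hoeffding's inequality now gives $|K_u\cap Y(\ell)|\le\delta2^m$.
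\end{proof}

\section{Lower Bound for MDS}\label{sec:lb}

We prove the lower bound by a reduction from a communication game on the torus $P$. Let $\cK$ be a set of $M$ \emph{keys} and let $\Sigma$ be a finite set. A family $(\cD_\kappa)_{\kappa\in\cK}$ of distributions on $\Sigma^P$ is \emph{hiding} if, for every player $v$, the marginal of $\cD_\kappa$ on $B_v$ does not depend on $\kappa$. In particular, its marginal at $v$ does not depend on $\kappa$, and we denote it by $\nu_v$.

\paragraph{The Game} A key $\kappa_0$ is fixed and known to everybody. Independently for each $i\in[k]$, draw a uniform key $\kappa_i$ and then a vector $a^i\sim\cD_{\kappa_i}$. For each $i\in[k]$, player $v$ receives a table $f^i_v:\cK\to\Sigma$ with
\[
f^i_v(\kappa_{i-1})=a^i_v.
\]
All other entries of the tables of $v$ are drawn from $\nu_v$, independently of each other and of everything else. The players communicate for $kR$ rounds. In each round, adjacent players exchange messages whose lengths are fixed in advance, and each player sends and receives at most $W$ bits in the whole game. Finally, each player outputs a list of at most $J$ keys. The players \emph{win} if some list contains $\kappa_k$.

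\medskip
The next two lemmas show that the game is hard, and that it can be won using a good dominating set.

\begin{lemma}\label{lem:game}
For every hiding family, a randomized protocol wins the game with probability at most
\[
k|P|\sqrt{W/M}+|P|J/M.
\]
\end{lemma}

\begin{lemma}\label{lem:graph}
Let $k,h,R,n$ be positive integers, let $Q$ be a power of two, and let $q=4R+8$ and $m=4q^2\log Q$. Suppose that
\[
4q^2\log q\le k,\qquad h\ge20k,\qquad Q\ge32hk,\qquad n\ge Q^{h+3k}.
\]
Then $|P|\le Q^k$. Moreover, there are a hiding family with $M=Q^h$ keys and a rule that turns the tables of the game into a connected $n$-node graph of diameter $O(R)$, such that the following always hold:
\begin{enumerate}[label=(\alph*)]
\item\label{it:sim} Each node is owned by a player, who can determine the edges at this node from its own tables. At most $2Q^{13k}$ edges join nodes with different owners, and the owners of any such pair are adjacent. These edges, the nodes, their owners, and the maximum degree do not depend on the tables.
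\item\label{it:complete} $\opt\le(2k+2)|P|$.
\item\label{it:sound} Each player $v$ owns a distinct node $F(v,\kappa)$ for each key $\kappa$. Every fractional dominating set of size at most $\frac{Q}{8h}|P|$ has $y_{F(v,\kappa_k)}\ge1/4$ for some $v$.
\end{enumerate}
\end{lemma}

We first derive the theorems, and then prove the lemmas in \cref{sec:graph,sec:game}.

\ThmTradeoff*

\begin{proof}
Set
\[
A=\lceil50/\eps\rceil,\qquad k=\left\lfloor\frac{\log n}{A\log(64A\rho\log^2n)}\right\rfloor,\qquad h=(A-3)k.
\]
In this proof, hidden constants depend only on $\eps$. We have $k=\Theta(K)$, and by choosing $c$ small we may assume that $k$ is larger than any given constant. Let $R$ be the largest integer such that $q=4R+8$ satisfies $4q^2\log q\le k$. Then $R=\Theta(\sqrt{k/\log k})$, so for small $c$ the algorithm runs for at most $kR$ rounds.

Let $Q$ be the largest power of two with $Q^{Ak}\le n$. Since $k\le\log n$, we have
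\begin{equation}\label{eq:Q}
Q>\tfrac12n^{1/(Ak)}\ge32A\rho\log^2n\ge32hk\rho.
\end{equation}
Thus \cref{lem:graph} applies. We may assume that $Q^{\eps/2}\ge2$, which gives $n<(2Q)^{Ak}\le Q^{Ak(1+\eps/2)}$. The message size $B=\lfloor n^{1-\eps}\rfloor$ therefore satisfies
\[
B\le Q^{Ak(1-\eps/2)}\le Q^{Ak-25k}=Q^{h-22k}.
\]

The players simulate the algorithm on the graph of \cref{lem:graph}, which is possible by property \ref{it:sim}. They encode each message between different owners, or its absence, with exactly $B+1$ bits. As $kR\le k^2\le Q$, we can take
\[
W=2\cdot2Q^{13k}\cdot kR\cdot(B+1)\le Q^{14k}B\le Q^{h-8k}.
\]
Let $J=Q|P|$. Player $v$ outputs all keys $\kappa$ with $y_{F(v,\kappa)}\ge1/4$ if there are at most $J$ of them, and outputs the empty list otherwise.

Suppose that the algorithm returns a fractional dominating set of size at most $\rho\cdot\opt$. By property \ref{it:complete} and \eqref{eq:Q}, this size is at most $4k\rho|P|\le\frac{Q}{8h}|P|$. So no player has more than $J$ keys to output, and the players win by property \ref{it:sound}. By \cref{lem:game}, this has probability at most
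\[
k|P|\sqrt{W/M}+|P|J/M\le Q^{2k}Q^{-4k}+Q^{2k+1-h}\le2Q^{-k}\le2n^{-1/(2A)}.
\]
For small $c$, this is at most $n^{-c}$. The probability is an average over the graphs of \cref{lem:graph}, so the bound holds for at least one of them.
\end{proof}

\ThmMain*

\begin{proof}
We may assume that $\eps<1$. For $2\le\rho\le\log^{O(1)}n$, we have $K=\Theta(\log n/\log\log n)$. Apply \cref{thm:tradeoff}.
\end{proof}

\subsection{The Lower Bound Graph}\label{sec:graph}

\begin{proof}[Proof of \cref{lem:graph}]
Take $\Lambda$, $\cC$, $\Even$, $\Odd$, and $\delta$ from \cref{lem:gadget}. The choice of $m$ gives
\begin{equation}\label{eq:sizes}
2^m\le|P|=Q^{4q^2\log q}\le Q^k\qquad\text{and}\qquad\delta=e^{-2\log Q}\le Q^{-2}.
\end{equation}
Let $s=2^m/Q^2$, which is an integer.

\paragraph{Curves} Let $\F$ and $\F'$ be the fields with $Q$ and $Q^2$ elements. The keys are the $M=Q^h$ polynomials over $\F$ of degree less than $h$. The \emph{curve} of a key $\kappa$ is
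\[
\Gamma(\kappa)=\{(z,\kappa(z)):z\in\F\}\subseteq\F^2.
\]
Since $|\Lambda|=4^m\le Q^{2h}$, we can also identify the labels with distinct polynomials over $\F'$ of degree less than $h$. In the same way, each label $\xi$ then has a curve $\Gamma'(\xi)\subseteq(\F')^2$. The curve of a key has $Q$ points and the curve of a label has $Q^2$ points. The curves of two distinct keys, or of two distinct labels, have fewer than $h$ common points.

\paragraph{The Hiding Family} Let $\Sigma$ be the set of maps from $\F^2$ to $\Lambda$. To draw $a\sim\cD_\kappa$, draw an independent labeling $\ell^b$ for each $b\in\F^2$, from $\Odd$ if $b\in\Gamma(\kappa)$ and from $\Even$ otherwise. Then set $a_v(b)=\ell^b(v)$. This family is hiding by \cref{lem:gadget}\ref{it:hide}. We write $\ell^{i,b}$ for the labelings that make up $a^i$, so that $a^i_v(b)=\ell^{i,b}(v)$.

\paragraph{The Graph} There are five kinds of nodes.
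\begin{itemize}
\item \emph{Elements.} Player $v$ owns one element for each tuple
\[
(v,t,b_0,b_1,\dots,b_k,c_1,\dots,c_k)
\]
with $t\in[s]$, $b_0\in\Gamma(\kappa_0)$, $b_1,\dots,b_k\in\F^2$, and $c_1,\dots,c_k\in(\F')^2$.

\item \emph{Table nodes.} For each $i\in[k]$ and each key $\kappa$, player $v$ owns a node $T(v,i,\kappa)$. With $a=f^i_v(\kappa)$, this node is adjacent to the elements of $v$ that satisfy
\[
b_{i-1}\in\Gamma(\kappa)\qquad\text{and}\qquad c_i\notin\Gamma'(a(b_i)).
\]

\item \emph{Cube nodes.} For each $(u,\lambda)\in\cC$, $i\in[k]$, $b\in\F^2$, and $t\in[s]$, player $u$ owns a node $S(u,\lambda,i,b,t)$. For every $v\in K_u$, this node is adjacent to the elements of $v$ that have this value of $t$ and satisfy
\[
b_i=b\qquad\text{and}\qquad c_i\in\Gamma'(\lambda(v)).
\]

\item \emph{Final nodes.} For each key $\kappa$, player $v$ owns a node $F(v,\kappa)$. It is adjacent to the elements of $v$ with $b_k\in\Gamma(\kappa)$.

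\item \emph{Hubs.} Each player owns one hub. It is adjacent to the table nodes, cube nodes, and final nodes of this player, and to the hubs of the adjacent players.
\end{itemize}
We attach enough leaves to one fixed hub to make the number of nodes exactly $n$. They belong to the owner of this hub.

The tables affect only the edges between table nodes and elements of the same player. An edge with two different owners joins either two hubs, or a cube node and an element, and in both cases the owners are adjacent. Every element is adjacent to a final node, so every node is within distance $2$ of a hub. The hubs form a copy of the torus, so the graph is connected and has diameter at most $q/2+4$. The rest of property \ref{it:sim}, and the fact that there are at most $n$ nodes before the leaves are added, follow by counting; see \cref{app:missing}.

\begin{claim}\label{claim:complete}
There is a dominating set of size at most $(2k+2)|P|$.
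\end{claim}

\begin{proof}
For each player $v$, take its hub, the node $F(v,\kappa_k)$, and the nodes $T(v,i,\kappa_{i-1})$ for $i\in[k]$. These are $(k+2)|P|$ nodes. For each $i\in[k]$ and $b\notin\Gamma(\kappa_i)$, the labeling $\ell^{i,b}$ was drawn from $\Even$. For each labeled cube $(u,\lambda)$ in the partition that \cref{lem:gadget}\ref{it:even} gives for $\ell^{i,b}$, take the nodes $S(u,\lambda,i,b,t)$ for all $t\in[s]$. This adds at most $k\cdot Q^2\cdot(|P|/2^m)\cdot s=k|P|$ nodes.

The hubs dominate all nodes other than the elements. Consider an element of $v$. If $b_k\in\Gamma(\kappa_k)$, it is adjacent to $F(v,\kappa_k)$. Otherwise, let $i$ be the smallest index with $b_i\notin\Gamma(\kappa_i)$. Then $i\ge1$ and $b_{i-1}\in\Gamma(\kappa_{i-1})$. Recall that $f^i_v(\kappa_{i-1})=a^i_v$. If $c_i\notin\Gamma'(a^i_v(b_i))$, the element is adjacent to $T(v,i,\kappa_{i-1})$. In the remaining case, let $(u,\lambda)$ be the cube that contains $v$ in the partition for $\ell^{i,b_i}$. Since $\lambda(v)=a^i_v(b_i)$, the element is adjacent to the chosen node $S(u,\lambda,i,b_i,t)$.
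\end{proof}

This proves property \ref{it:complete}. For property \ref{it:sound}, we construct packing values that put a small load on every node except the correct final nodes.

\begin{claim}\label{claim:sound}
There are packing values with $\sum_wx_w\ge|P|/2$ such that each node $F(v,\kappa_k)$ has load at most $1$, and every other node has load at most $2h/Q$.
\end{claim}

\begin{proof}
For $i\in[k]$ and $b\in\Gamma(\kappa_i)$, the labeling $\ell^{i,b}$ was drawn from $\Odd$. Let $Y^*$ be the intersection of the $kQ$ sets $Y(\ell^{i,b})$ from \cref{lem:gadget}\ref{it:odd}. By \eqref{eq:sizes}, we have $|Y^*|\ge(1-kQ\delta)|P|\ge|P|/2$. Call an element of $v$ \emph{critical} if $v\in Y^*$ and
\[
b_i\in\Gamma(\kappa_i)\quad\text{and}\quad c_i\in\Gamma'(a^i_v(b_i))\qquad\text{for all }i\in[k].
\]
Each player in $Y^*$ spreads one unit of packing value evenly over its critical elements. All other nodes get the value $0$. The total is $|Y^*|$.

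In a uniformly random critical element of $v\in Y^*$, the coordinates $t,b_0,\dots,b_k$ are independent, $t$ is uniform in $[s]$, and $b_i$ is uniform in $\Gamma(\kappa_i)$. Given these coordinates, $c_i$ is uniform in $\Gamma'(a^i_v(b_i))$. We use this to bound the loads.
\begin{itemize}
\item Hubs and leaves have load $0$. The load of an element is its own value, which is at most $1/Q$.
\item The node $F(v,\kappa_k)$ has load at most $1$. For $\kappa\ne\kappa_k$, a critical neighbor of $F(v,\kappa)$ has $b_k\in\Gamma(\kappa)\cap\Gamma(\kappa_k)$, so the load is at most $h/Q$.
\item The node $T(v,i,\kappa_{i-1})$ has no critical neighbor, because of the condition on $c_i$. For $\kappa\ne\kappa_{i-1}$, a critical neighbor of $T(v,i,\kappa)$ has $b_{i-1}\in\Gamma(\kappa)\cap\Gamma(\kappa_{i-1})$, so the load is at most $h/Q$.
\item The node $S(u,\lambda,i,b,t)$ has no critical neighbor if $b\notin\Gamma(\kappa_i)$. Otherwise, let $v\in K_u\cap Y^*$. The critical elements of $v$ with this $t$ and with $b_i=b$ have total value $1/(sQ)=Q/2^m$. If $\lambda(v)\ne\ell^{i,b}(v)$, at most an $h/Q^2$ fraction of them have $c_i\in\Gamma'(\lambda(v))$. By \cref{lem:gadget}\ref{it:odd}, at most $\delta2^m$ players $v\in K_u\cap Y^*$ have $\lambda(v)=\ell^{i,b}(v)$. Hence, the load is at most
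\[
\frac{Q}{2^m}\left(\delta2^m+2^m\cdot\frac{h}{Q^2}\right)\le\frac{1+h}{Q}\le\frac{2h}{Q}.\qedhere
\]
\end{itemize}
\end{proof}

Let $y$ be a fractional dominating set of size at most $\frac{Q}{8h}|P|$. By \cref{lem:duality} and \cref{claim:sound},
\[
\frac{|P|}2\le\frac{2h}{Q}\cdot\frac{Q}{8h}|P|+\sum_{v\in P}y_{F(v,\kappa_k)}.
\]
So the last sum is at least $|P|/4$, and one of its terms is at least $1/4$. This proves property \ref{it:sound}.
\end{proof}

\subsection{Pointer Chasing on the Torus}\label{sec:game}

We remove the tables one phase at a time. In place of a table, a player is told the relevant entry, but only at the time when its phase begins.

\begin{proof}[Proof of \cref{lem:game}]
For $i\in[k]$, the \emph{$i$-delayed game} differs from the game only in how the inputs arrive. At the start, player $v$ receives the tables $f^j_v$ for $j>i$. For $j\le i$, it never receives $f^j_v$. Instead, it is given the pair $(\kappa_{j-1},a^j_v)$ at the end of round $(j-1)R$, where the end of round $0$ is the start of the game. Let $\omega_i$ be the best winning probability in the $i$-delayed game. It is attained by a deterministic protocol, since the coins can be fixed by averaging.

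In the $1$-delayed game, a player can draw the missing entries of $f^1_v$ by itself. So no protocol for the original game wins with probability more than $\omega_1$.

Consider a deterministic protocol for the $k$-delayed game. The vector $a^k$ is handed out only $R$ rounds before the end. Hence, the output of $v$ is a function of the pairs $(\kappa_j,a^j)$ with $j<k$ and of the restriction of $a^k$ to $B_v$. Since the family is hiding, all this is independent of $\kappa_k$. So the list of $v$ contains $\kappa_k$ with probability at most $J/M$, and $\omega_k\le|P|J/M$. The lemma now follows from \cref{claim:step}.
\end{proof}

\begin{claim}\label{claim:step}
For $1\le i<k$, we have $\omega_i\le\omega_{i+1}+|P|\sqrt{W/M}$.
\end{claim}

\begin{proof}
Fix a deterministic protocol $\mathcal A$ that wins the $i$-delayed game with probability $\omega_i$. Let $\mu_v$ be the distribution of a table whose $M$ entries are drawn independently from $\nu_v$. Let $\mathcal E_v$ be the set of tables $g$ with $g(\kappa_i)=a^{i+1}_v$.

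\paragraph{The New Protocol} We construct a protocol $\mathcal A'$ for the $(i+1)$-delayed game. Each player $v$ privately draws a fake table $g_v\sim\mu_v$. For the first $iR$ rounds, it follows $\mathcal A$ with $g_v$ in place of $f^{i+1}_v$. It then computes the set $\cR_v$ of all tables that are consistent with its behavior. That is, $g\in\cR_v$ if player $v$, running $\mathcal A$ with $g$ in place of $f^{i+1}_v$, with its actual other inputs and its actual incoming messages, would send exactly the messages that it sent in these rounds. Note that $g_v\in\cR_v$.

At the end of round $iR$, the player is given $(\kappa_i,a^{i+1}_v)$, so it knows $\mathcal E_v$. It draws a new table from $\mu_v$ conditioned on $\cR_v\cap\mathcal E_v$, and continues $\mathcal A$ as if it had held this table from the start. If $\mu_v(\cR_v\cap\mathcal E_v)=0$, it keeps $g_v$. The message lengths are the same as in $\mathcal A$.

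\paragraph{Comparing the Protocols} Let $Z$ consist of all keys, all vectors $a^j$, and all tables $f^j_u$ with $j\ge i+2$. It has the same distribution in both games. Let $\Pi$ be the transcript of all messages in the first $iR$ rounds. A pair of values $(z,\pi)$ of $(Z,\Pi)$ determines the sets $\cR_v$ and $\mathcal E_v$. Given $Z=z$, induction over the rounds shows that the transcript is $\pi$ if and only if every player $v$ uses a table in $\cR_v$ for phase $i+1$.

Given $Z$, these tables are independent across players in both protocols. The table of $v$ has distribution $\mu_v(\,\cdot\mid\mathcal E_v)$ in $\mathcal A$, and distribution $\mu_v$ in $\mathcal A'$. Therefore,
\[
\Pr_{\mathcal A}[\pi\mid z]=\prod_v\mu_v(\cR_v\mid\mathcal E_v)\qquad\text{and}\qquad\Pr_{\mathcal A'}[\pi\mid z]=\prod_v\mu_v(\cR_v).
\]
If the second probability is zero, then so is the first. Otherwise, by Bayes' rule, their ratio is $\prod_vr_v$, where
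\[
r_v=\frac{\mu_v(\mathcal E_v\mid\cR_v)}{\nu_v(a^{i+1}_v)}.
\]

Condition on a pair $(z,\pi)$ that has positive probability under $\mathcal A$. In $\mathcal A$, the tables $f^{i+1}_v$ are then independent, with distributions $\mu_v(\,\cdot\mid\cR_v\cap\mathcal E_v)$. This is exactly how $\mathcal A'$ draws its new tables. So both protocols have the same conditional probability of winning. It follows that $\omega_i-\omega_{i+1}$ is at most the total variation distance between the two distributions of $(Z,\Pi)$. Writing $(r)_+=\max\{r,0\}$, we obtain
\begin{equation}\label{eq:tv}
\omega_i-\omega_{i+1}\le\E\Big[\Big(1-\prod_vr_v\Big)_+\Big]\le\sum_v\E\big[(1-r_v)_+\big].
\end{equation}
Here and below, expectations refer to the execution of $\mathcal A'$. The second inequality holds because $\prod_vr_v\ge\prod_v\min\{r_v,1\}\ge1-\sum_v(1-r_v)_+$.

\paragraph{Bounding One Factor} Fix a player $v$. Let $Z'$ consist of the pairs $(\kappa_j,a^j)$ with $j\notin\{i,i+1\}$, the key $\kappa_{i+1}$, all tables $f^j_u$ with $j\ge i+2$, and all fake tables $g_u$. In $\mathcal A'$, no player receives $\kappa_i$ or any part of $a^{i+1}$ before the end of round $iR$. The vector $a^i$ is handed out at the end of round $(i-1)R$. Hence, $\cR_v$ is a function of $Z'$ and of the restriction of $a^i$ to $B_v$. We now use three facts:
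\begin{enumerate}
\item The pair $(\kappa_i,a^i)$ is independent of $(Z',a^{i+1})$.
\item The key $\kappa_i$ is independent of the restriction of $a^i$ to $B_v$, because the family is hiding.
\item Given $Z'$, the vector $a^{i+1}$ has distribution $\cD_{\kappa_{i+1}}$, so $a^{i+1}_v$ has distribution $\nu_v$.
\end{enumerate}
Together they show that, conditioned on $\cR_v$, the key $\kappa_i$ is uniform and $a^{i+1}_v$ is an independent sample from $\nu_v$. Let $\nu_{v,\kappa}$ be the distribution of the entry at $\kappa$ under $\mu_v(\,\cdot\mid\cR_v)$. By \cref{lem:pinsker},
\begin{align*}
\E\big[(1-r_v)_+\mid\cR_v\big]
&=\frac1M\sum_{\kappa}\ \sum_{a:\,\nu_v(a)>0}\nu_v(a)\left(1-\frac{\nu_{v,\kappa}(a)}{\nu_v(a)}\right)_+\\
&=\frac1M\sum_\kappa\TV(\nu_{v,\kappa},\nu_v)\le\sqrt{\frac1{2M}\ln\frac1{\mu_v(\cR_v)}}.
\end{align*}

Finally, fix $Z$ and all fake tables except $g_v$, whose distribution is still $\mu_v$. The set $\cR_v$ is now determined by the at most $W$ bits that $v$ sends and receives, so it takes at most $2^W$ values. Since $g_v\in\cR_v$, it takes the value $\cR$ with probability at most $\mu_v(\cR)$. Thus $\E[1/\mu_v(\cR_v)]\le2^W$. By Jensen's inequality, $\E[\ln(1/\mu_v(\cR_v))]\le W\ln2$, and by another application of it, $\E[(1-r_v)_+]\le\sqrt{W/M}$. Substituting this into \eqref{eq:tv} proves the claim.
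\end{proof}

\begin{remark}[Set cover]
The proof only uses that the output covers the elements and has size at most $\rho(2k+2)|P|$. So it also applies to unweighted set cover and its linear programming relaxation, where the network is the incidence graph of sets and elements. The sets are the table nodes, cube nodes, and final nodes.
\end{remark}

\begin{remark}[The remaining gap]\label{rem:gap}
For a polylogarithmic ratio, the number of phases is $\Theta(\log n/\log\log n)$. The exponent $3/2$, rather than $2$, comes from \cref{lem:gadget}, which needs dimension $m\gg R^2$ to hide a bit for $R$ rounds. We do not know a replacement with a polynomially larger radius. A similar gap, between roughly $\sqrt{\log n}$ and $\log n$, is open for approximate vertex cover in the \LOCAL model \cite{Dav26,KS26}.
\end{remark}

\section{Algorithm for Large Messages}\label{sec:upper}

The algorithm combines known ingredients. We split the graph into clusters, and in each cluster we run a greedy algorithm with doubling probabilities, as in \cite{GMRV20,DGI22}. By sampling elements, as in \cite{HIMV16}, the root of a cluster can simulate a constant fraction of this algorithm at once. The clusters come from the exponential start time method of Miller, Peng, and Xu.

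\begin{lemma}[\cite{MPX13,MPVX15}]\label{lem:mpx}
There is an $O(\log n)$-round randomized algorithm with $O(\log n)$-bit messages that partitions the nodes into clusters, each spanned by a rooted tree of depth $O(\log n)$. For every node $w$, the expected number of clusters that intersect $N^+_w$ is $O(1)$.
\end{lemma}

\ThmUB*

\begin{proof}
Assume that $\Delta\ge2$, and apply \cref{lem:mpx}. For a cluster $C$, let $\opt_C$ be the smallest number of nodes of the graph that dominate $C$. Charging each node $w$ of an optimal solution once for each cluster that intersects $N^+_w$ gives $\E[\sum_C\opt_C]=O(\opt)$. So it suffices to dominate each cluster $C$ with $O(\log\Delta)\cdot\opt_C$ nodes in expectation.

\paragraph{Algorithm for One Cluster} A \emph{candidate} is a node $w$ such that $N^+_w$ intersects $C$. Its \emph{residual set} consists of the nodes in $N^+_w\cap C$ that are not yet dominated by the nodes selected for $C$. There is one stage for each threshold $\tau=2^{\lceil\log(\Delta+1)\rceil},\dots,2,1,\frac12$, in this order. All candidates are active when a stage begins. The stage has steps $j=0,\dots,\lceil\log n\rceil$, and step $j$ is as follows.
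\begin{enumerate}
\item Draw a fresh sample that contains each node of $C$ independently with probability $p_\tau=\min\{1,100\ln n/\tau\}$.
\item Deactivate each candidate whose residual set contains fewer than $p_\tau\tau$ sampled nodes.
\item Select each active candidate independently with probability $\min\{1,2^j/n\}$.
\end{enumerate}
By the Chernoff bound, with probability $1-O(n^{-3})$, the following holds in all clusters and steps. Line 2 deactivates every candidate whose residual set has size at most $\tau/2$, and none whose residual set has size at least $2\tau$. In that case, all residual sets are smaller than $2\tau$ after the stage, because the last step selects all active candidates. In particular, $C$ is dominated in the end. Also, at most $4\tau\cdot\opt_C$ nodes of $C$ are undominated when stage $\tau$ begins.

Fix a stage and a node $w\in C$ that is undominated when it begins. Let $\chi_w$ be the number of nodes of $N^+_w$ that are selected in the step that first dominates $w$, or $0$ if this stage has no such step. We show that $\E[\chi_w]\le3$. Let $\beta_j$ be the sum of the selection probabilities in $N^+_w$ in step $j$. Then $\beta_0\le1$ and $\beta_{j+1}\le2\beta_j$. Let $U_j$ be the event that $w$ is undominated before step $j$. Given the history up to line 3 of step $j$, an undominated $w$ stays undominated with probability at most $e^{-\beta_j}$. Since $\beta e^{-\beta}\le1-e^{-\beta}$, we get $\E[\beta_j\mathbf 1_{U_{j+1}}]\le\Pr[U_j\setminus U_{j+1}]$. Hence,
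\[
\E[\chi_w]=\sum_j\E[\beta_j\mathbf 1_{U_j}]\le1+2\sum_j\E[\beta_j\mathbf 1_{U_{j+1}}]\le3.
\]
Unless a Chernoff bound fails, each selected candidate has more than $\tau/2$ nodes in its residual set, so the stage selects at most $\frac2\tau\sum_w\chi_w$ nodes. Apart from this failure event, each of the $O(\log\Delta)$ stages therefore contributes at most $24\cdot\opt_C$ to the expected size.

\paragraph{Implementation} Attach each candidate outside $C$ to the tree of $C$ as a leaf. Each edge is then used by at most two clusters. Group the stages into $O(1/\eps)$ epochs of at most $\lceil\frac\eps2\log n\rceil$ consecutive stages. When an epoch begins, each undominated node of $C$ decides which samples of the epoch contain it, and tells its neighbors. For each step of the epoch, each candidate then lists the sampled nodes of its current residual set.

If the first threshold of the epoch is $\tau_0$, the residual sets are smaller than $4\tau_0$. So a list for threshold $\tau$ has expected length at most $4\tau_0p_\tau=O(n^{\eps/2}\log n)$, and with probability $1-O(n^{-3})$ all lists have length $O(n^{\eps/2}\log n)$. Longer lists are truncated. All lists for $C$ together have $O(n^{1+\eps/2}\log^4n)=O(n^{1+\eps})$ bits, and they reach the root in $O(\log n)$ rounds.

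The root can now simulate the entire epoch. Indeed, a node listed for some step is dominated by an earlier selection in the epoch exactly when it appears in the list of a selected candidate for that same step. The root sends the selected nodes down the tree, and they inform their neighbors. Each epoch takes $O(\log n)$ rounds. After the last one, any undominated node joins the solution, so the output is always a dominating set. The failure events add only $O(n\cdot n^{-3})$ to its expected size.
\end{proof}

\appendix

\section{Missing Proofs}\label{app:missing}

\begin{claim}
Before the leaves are added, the graph of \cref{sec:graph} has at most $Q^{h+3k}$ nodes. At most $2Q^{13k}$ of its edges join nodes with different owners. With or without the leaves, its maximum degree does not depend on the tables.
\end{claim}

\begin{proof}
We use \eqref{eq:sizes}, together with $k+1\le Q/2$ and $M=Q^h\ge Q^{20k}$. The number of elements is
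\[
|P|\cdot s\cdot Q\cdot(Q^2\cdot Q^4)^k\le Q^{8k},
\]
and the number of cube nodes is
\[
4^m|P|\cdot k\cdot Q^2\cdot s=8^m|P|k\le Q^{5k}.
\]
There are $(k+1)M|P|\le Q^{2k}M$ table nodes and final nodes, and at most $Q^k$ hubs. The total is at most $Q^{2k}M+3Q^{8k}\le Q^{h+3k}$.

There are at most $Q^{5k}\cdot Q^{8k}$ edges between cube nodes and elements, and at most $Q^{2k}$ edges between hubs. This gives the second statement.

Each point of $\F^2$ lies on the curves of exactly $M/Q$ keys. So an element has degree at most $(k+1)M/Q+Q^{5k}\le M$. A table node, cube node, or final node has degree at most $Q^{8k}+1\le M$. A hub has degree at least $(k+1)M$. Hence, the maximum degree is attained at a hub, and the degrees of the hubs do not depend on the tables.
\end{proof}

\end{document}
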